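\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DT}{\mathrm{DT}}
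\newcommand{\GV}{\mathrm{GV}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Coh}{\mathfrak{Coh}}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\GG{\mathbb G}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\fa{\mathfrak a}\def\fm{\mathfrak m}\def\fT{\mathfrak T}

\title[Motivic $\chi$-independence for Calabi--Yau threefolds]{Motivic $\chi$-independence for one-dimensional sheaves on arbitrary Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Donaldson--Thomas motive of the moduli space of stable one-dimensional sheaves on any smooth projective Calabi--Yau threefold, regarded as a Voevodsky motive over the Chow variety, is Zariski locally independent of the coprime Euler characteristic. This answers, locally over the Chow variety, a question raised by Hoskins and Pepin Lehalleur after they had treated Higgs bundles. We also lift to Voevodsky motives the perverse decomposition from which Maulik and Toda define Gopakumar--Vafa invariants. There is no reason for these motives to be abelian, and we make no use of conservativity. Instead we project to the plane and write all the moduli spaces as critical loci of a single function on a space of plane curves. The isomorphism is then obtained by applying motivic vanishing cycles to an algebraic correspondence, which we invert by a specialisation argument.
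\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex threefold with a nowhere vanishing $3$-form $\Omega$. Fix an ample divisor $H$ and a curve class $\beta$. For a non-zero integer $\chi$ coprime to $H\cdot\beta$, the $H$-stable one-dimensional sheaves on $X$ of class $\beta$ and Euler characteristic $\chi$ form a projective scheme $\cM_\chi$. Sending a sheaf to its fundamental cycle gives the Hilbert--Chow morphism
\[ \rho_\chi:\cM_\chi\ra\Chow_\beta(X), \]
which plays the role of the Hitchin fibration. The scheme $\cM_\chi$ can be very singular, but it is locally the critical locus of a function on a smooth variety. Once an orientation is chosen, the vanishing cycles of these functions define a perverse sheaf $\varphi_\chi$ on $\cM_\chi$, the Donaldson--Thomas sheaf \cite{BBJ,BBDJS}.

\subsection{$\chi$-independence for one-dimensional sheaves}

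Maulik and Toda \cite{MT} define the Gopakumar--Vafa invariants of $X$ from the perverse cohomology sheaves of $(\rho_1)_*\varphi_1$. Toda \cite{Toda} conjectured that the choice $\chi=1$ is immaterial, refining a conjecture of Joyce and Song in genus zero \cite{JS}. The moduli spaces themselves do depend on $\chi$: in general the only evident symmetries are $\chi\mapsto-\chi$ and $\chi\mapsto\chi+D\cdot\beta$ for a divisor $D$.

For the moduli spaces of Higgs bundles on a curve $C$, which correspond to the non-compact threefold $T^*C\times\AA^1$, Hoskins and Pepin Lehalleur \cite[Theorem 1.2]{HPL} proved that $\chi$-independence holds for Voevodsky motives. It therefore holds for Chow groups as well as for cohomology. They asked in \cite[\S1.2]{HPL} whether $\chi$-independence for Calabi--Yau threefolds is also a motivic phenomenon. Their proof lifts a known cohomological isomorphism, using that the Betti realisation is conservative on abelian motives. This is not available for a general threefold. For instance, if $\beta$ is the fibre class of a Weierstrass elliptic fibration, then $\cM_1\simeq X$, whose motive is not expected to be abelian in general.

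\subsection{Results and methods}

Suppose that an open subset of $\cM_\chi$ is the critical locus of a function $F$ on a smooth variety, compatibly with the canonical d-critical structure of $\cM_\chi$. We call this a \emph{global critical chart}. The motivic vanishing cycles of $F$ define a Voevodsky motive $\DT_\chi$ on this open subset, whose Betti realisation is $\varphi_\chi$ (Definition \ref{def DT}).

\begin{thm}[Motivic $\chi$-independence]\label{main}
Let $X$ be any smooth projective complex threefold with trivial canonical bundle, let $\beta$ be any curve class, and let $\chi$ and $\chi'$ be non-zero integers coprime to $H\cdot\beta$. Every point of $\Chow_\beta(X)$ has a Zariski open neighbourhood $W$ over which $\cM_\chi$ and $\cM_{\chi'}$ have global critical charts of the same dimension, inducing Calabi--Yau orientations, for which there is an isomorphism in $\DM(W,\QQ)$
\[ (\rho_\chi)_*\DT_\chi\simeq(\rho_{\chi'})_*\DT_{\chi'} \]
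commuting with the monodromy.
\end{thm}

There is no restriction on the cycles in $W$: they may be non-reduced and reducible, with non-planar singularities. The theorem implies $\chi$-independence for the critical higher Chow groups over $W$. Its numerical shadow is Toda's conjecture in the coprime case (Corollary \ref{cor results}).

Our second result is that the perverse sheaves underlying the Gopakumar--Vafa invariants come from motives.

\begin{thm}[Gopakumar--Vafa motives]\label{main GV}
In the situation of Theorem \ref{main}, there are finitely many constructible motives $\GV_i\in\DM(W,\QQ)$, the same for $\chi$ and $\chi'$, whose Betti realisations are perverse sheaves and which satisfy
\[ (\rho_\chi)_*\DT_\chi\simeq\bigoplus_i\GV_i[-i]. \]
\end{thm}

The proofs have three steps. Fix a cycle $\gamma$ with support $Z$. A general projection $X\dashrightarrow\PP^2$ is a submersion along $Z$. Integrating $\Omega$ along its fibres embeds an analytic neighbourhood of $Z$ into a torsor under $K_{\PP^2}$. Since this line bundle is negative, stable sheaves on $X$ near $\gamma$ project to stable sheaves on $\PP^2$ and are determined by their projections (Section \ref{sec nbhd}).

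The moduli space $\cN_\chi$ of stable sheaves on the plane is smooth. We show that, near $\gamma$, the scheme $\cM_\chi$ is the critical locus in $\cN_\chi$ of a function $f$ of the supporting plane curve alone, and that \emph{$f$ does not depend on $\chi$}. We identify the d-critical structures by degenerating the torsor to the total space of $K_{\PP^2}$, and we make $f$ algebraic by faithful flatness (Section \ref{sec charts}).

It then suffices to apply the motivic vanishing cycles functor of $f$ to an isomorphism between the relative motives of $\cN_\chi$ and $\cN_{\chi'}$. We construct one over an open set of integral curves, by averaging the twists by the points where the curve meets a fixed cubic. Motivic nearby cycles show that every extension of this correspondence is invertible (Section \ref{sec plane}).

\subsection{Related works and further directions}

Cohomological $\chi$-independence was proved by Maulik and Shen \cite{MS-chi} for toric del Pezzo surfaces and twisted Higgs bundles, and by Kinjo and Koseki \cite{KK} for local curves. The device of applying the vanishing cycles of a function pulled back from a Hitchin base is due to Maulik and Shen \cite{MS}; it was used in \cite{KK} and, for motives, in \cite{HPL}. Kinjo and Masuda \cite{KM}, building on \cite{BCS}, describe the moduli of sheaves on a local curve as a critical locus by viewing it as a torsor under the canonical bundle of a surface. Sections \ref{sec nbhd} and \ref{sec charts} show that such a description exists near every curve in every Calabi--Yau threefold. Related torsors appear in Ferrari's work on matrix models \cite{Ferrari}, and our function is a version of the Abel--Jacobi potential studied by Clemens \cite{Clemens}.

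Maulik, Shen and Yin proved the motivic decomposition conjecture of Corti and Hanamura \cite{CH} for compactified Jacobians of integral planar curves \cite{MSY1}. They then proved it for Hitchin systems, together with relative motivic $\chi$-independence \cite{MSY2}. We use \cite{MSY1} for Theorem \ref{main GV}, but not for Theorem \ref{main}. Section \ref{sec plane} adapts to the plane the idea, found in \cite{HMMS,MSY2}, of specialising from parabolic parameters for which all curves are integral.

Our results are local over the Chow variety. We do not glue the motives attached to different charts, which in $\DM$ would require higher coherence data, and we do not claim an isomorphism over all of $\Chow_\beta(X)$. We also do not treat strictly semistable sheaves. It would be interesting to remove both restrictions.

\subsection*{Motivic set-up}
Unless stated otherwise, schemes are separated and of finite type over $\CC$. We write $\DM(B)=\DM(B,\QQ)$ for the category of \'etale motives with rational coefficients. It has the six operations, tame nearby cycles $\psi_f$ and vanishing cycles $\phi_f$ \cite{Ayoub,Ayoub-etale}. As in \cite[Appendix A]{HPL}, $\phi_f$ is the unshifted cone of the specialisation map, and we view it as an endofunctor of $\DM(B)$ by extending by zero. The functors $\psi_f$ and $\phi_f$ commute with proper pushforward and smooth pullback. On constructible objects, all these functors commute with the Betti realisation \cite{Ayoub-Betti}. We use the following standard facts.
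\begin{enumerate}[(M1)]
\item Universal homeomorphisms induce equivalences on $\DM$, and morphisms satisfy descent along finite Galois covers. A morphism of constructible motives which vanishes at a geometric generic point vanishes on a non-empty open set \cite{Ayoub-etale,CD}.
\item If $g:V\ra B$ and $g':V'\ra B$ are projective, with $V$ and $V'$ smooth of pure dimension $d$, then
\[\Hom(g_*\one,g'_*\one)=\CH_d(V\times_BV')_\QQ.\]
This is compatible with restriction to open subsets of $B$ and with pushforward along finite morphisms $B\ra B'$ \cite{Jin}.
\end{enumerate}

\noindent\textbf{Notation.} Throughout, $S:=\PP^2$ and $K:=K_S=\cO_S(-3)$.

\section{Background on moduli of one-dimensional sheaves}

In this section, we recall the moduli spaces on $X$ and on the plane, and the properties of the d-critical structure that we need.

\subsection{Sheaves and their supports}\label{sec sheaves}

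The slope of a pure one-dimensional sheaf $F$ on $X$ is $\chi(F)/H\cdot[F]$. Under our coprimality assumption, semistable sheaves are stable. We give $\Chow_\beta(X)$ its seminormal structure. The morphism $\rho_\chi$ is then defined on the seminormalisation of $\cM_\chi$. We suppress this, as it changes neither the \'etale site nor the category of motives.

For coprime $n>0$ and $\chi$, let $\cN_\chi$ be the moduli space of stable one-dimensional sheaves on $S$ of degree $n$ and Euler characteristic $\chi$. By Le Potier \cite{LP}, it is a smooth irreducible projective variety of dimension $n^2+1$ with a universal sheaf $\cG$. The Fitting support defines a morphism
\[ h_\chi:\cN_\chi\ra\cA:=|\cO_S(n)|, \]
whose fibres over integral curves are compactified Jacobians. The canonical bundle of $\cN_\chi$ is $h_\chi^*\cO_{\cA}(-3n)$; see \cite{Woolf}.

\subsection{The d-critical structure}\label{sec dcrit}

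Let $M$ be a closed subscheme of a smooth variety $V$, with ideal $\cI$. A d-critical structure on $M$ \cite{Joyce} is in particular a section $s$ of $\cO_V/\cI^2$ which vanishes on $M_{\mathrm{red}}$ and satisfies $ds\in\cI\Omega_V^1$. Such sections do not depend on the embedding. A \emph{global critical chart} for $(M,s)$ is a pair $(V,F)$ with $M=\Crit(F)$ as schemes and $s=F\bmod\cI^2$.

The d-critical structure $s_\chi$ of $\cM_\chi$ is induced by the $(-1)$-shifted symplectic form of \cite{PTVV}; see \cite[Theorem 6.6]{BBJ} and \cite[Theorem 3.18]{BBBJ}. Write $\DR(R)$ for the derived de Rham complex of a connective commutative dg algebra $R$, completed for its Hodge filtration $\mathrm{Fil}^\bullet$. A perfect complex $\cF$ on $X\times\Spec R$ has a Chern character relative to $X$
\[ \ch_2(\cF)\in H^4\big(R\Gamma(X,\cO_X)\otimes \mathrm{Fil}^2\DR(R)\big). \]
Applying the trace $R\Gamma(X,\cO_X)\ra\CC[-3]$ defined by $\Omega$ gives a closed $2$-form of degree $-1$,
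\[ \omega(\cF)\in H^1(\mathrm{Fil}^2\DR(R)). \]
By definition, this is the pullback of the shifted symplectic form. We need three properties of this construction.

\begin{enumerate}[(D1)]
\item \emph{It is local near the support.} Suppose that $\cF$ is supported on $Z\times\Spec R$, with $Z\subset X$ closed. The Chern character is natural on affine opens of $X$ and is trivialised off $Z$, so it lifts to the local cohomology $R\Gamma_Z(X,\cO_X)$. Local cohomology and perfect complexes with support are unchanged by completing along $Z$. So is the trace, which is computed by residues. Hence $\omega(\cF)$ depends only on the completion of $(X,\Omega)$ along $Z$. The same definition applies to complexes with proper support on any smooth formal threefold with a volume form, and to families of such threefolds, and it commutes with base change.

\item \emph{The underlying $2$-form is Serre duality.} Up to a universal non-zero constant, it is $(v,w)\mapsto\int\Omega\cdot\tr(v\circ w)$, where tangent vectors are identified with their Kodaira--Spencer classes \cite[\S2.3]{PTVV}.

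\item \emph{It determines $s_\chi$ as follows.} Let $P=\CC[[u_1,\dots,u_r]]$ and $\widehat\cO_{\cM_\chi,x}=P/I$. There is a natural filtered map from $\DR(P/I)$ to $\Omega_P^\bullet$, the latter being filtered by the subcomplexes $I^{p-\bullet}\Omega_P^\bullet$. Up to a universal sign, it sends the form of the universal sheaf to the class of $ds_\chi$ in
\[ \{\eta\in I\Omega^1_P: d\eta=0\}/d(I^2). \]
\end{enumerate}
Let us make (D3) explicit. Suppose that $I$ is generated by the partial derivatives of a function $F$ with $F(0)=0$. Let $P[\xi_1,\dots,\xi_r]$ be the Koszul algebra in which $\xi_i$ has degree $-1$ and differential $\partial F/\partial u_i$. The filtered map from its de Rham complex to $\Omega_P^\bullet$ is given by $\xi_i\mapsto0$ and $d\xi_i\mapsto-\partial F/\partial u_i$. It therefore sends $\sum d\xi_i\,du_i$ to $-dF$. Applied to a Darboux chart, this recovers the definition of $s_\chi$ in \cite{BBJ}. More generally, suppose that the universal sheaf extends to a complex $\cF$ over this Koszul algebra. Then for $\kappa\in\CC$ we have
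\begin{equation}\label{eq darboux}
\omega(\cF)=\kappa\sum_i d\xi_i\,du_i\quad\Longrightarrow\quad s_\chi=\kappa F\bmod I^2 .
\end{equation}

Forms over $P$ are always continuous. That is, one works over $P/(u_1^k,\dots,u_r^k)$ and modulo $\mathrm{Fil}^N$, and lets $k$ and $N$ tend to infinity. The cotangent complexes of these quotients are pro-isomorphic to the reductions of $\Omega^1_P$. By Krull's intersection theorem, the truncations of the form determine $s_\chi$.

\subsection{Donaldson--Thomas motives}

\begin{defn}\label{def DT}
The \emph{Donaldson--Thomas motive} of a global critical chart $(V,F)$ for an open subset $M\subset\cM_\chi$ is
\[ \DT_\chi:=\phi_F(\one_V)[\dim V-1]. \]
It is supported on $M$ by smooth base change, and we regard it as an object of $\DM(M)$.
\end{defn}

By \cite{Ayoub-Betti} and the defining property of the Donaldson--Thomas sheaf \cite[Theorem 6.9]{BBDJS}, the Betti realisation of $\DT_\chi$ is $\varphi_\chi$ for the orientation $K_V|_M$. We omit the customary Tate twist, since we only compare charts of equal dimension. Following \cite{MT}, an orientation is \emph{Calabi--Yau} if its underlying line bundle is trivial locally over the Chow variety.

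\section{Relative motives of moduli spaces of sheaves on the plane}\label{sec plane}

In this section, we fix $n$ and a smooth cubic $E\subset S$. We replace $\cA$ by the open subset $\cA_E$ of curves not containing $E$, and $\cN_\chi$ by the preimage of $\cA_E$. All Euler characteristics are coprime to $n$. Our aim is the following statement.

\begin{thm}\label{thm plane}
The isomorphism class of $(h_\chi)_*\one\in\DM(\cA_E)$ does not depend on $\chi$. Moreover, there is a decomposition
\[ (h_\chi)_*\one[n^2+1]\simeq\bigoplus_i\cP_i[-i] \]
in which the Betti realisation of each $\cP_i$ is perverse.
\end{thm}

\subsection{Flags along the cubic}

Put $m:=3n$ and
\[ Y:=\{(p_1,\dots,p_m)\in E^m:\cO_E(p_1+\dots+p_m)\simeq\cO_E(n)\}\simeq E^{m-1}. \]
The quotient of $Y$ by the symmetric group $S_m$ is $|\cO_E(n)|$. Intersection with $E$ defines a smooth surjection $\cA_E\ra|\cO_E(n)|$. Let $\widetilde\cA$ be its base change to $Y$, and let $\nu:\widetilde\cA\ra\cA_E$ be the projection.

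Let $\Coh_m$ be the stack of length $m$ sheaves on $E$, and let $\widetilde\Coh_m$ be the stack of such sheaves with a full flag of subsheaves. The support map $\widetilde\Coh_m\ra E^m$ is smooth: \'etale locally it is the map $[\mathfrak b/B]\ra\mathfrak t$ for a Borel subgroup of $\mathrm{GL}_m$ \cite{Laumon}. The determinant $\Coh_m\ra\Pic^m(E)$ is also smooth, since its source is smooth and translations act transitively on its target. Let $\fT$ be its fibre over $\cO_E(n)$, a smooth divisor in $\Coh_m$. Let $\widetilde\fT\subset\widetilde\Coh_m$ be the preimage of $\fT$.

For $G\in\cN_\chi$, the equation of $E$ is a non-zero-divisor on $G$. Restriction to $E$ therefore defines a morphism $\cN_\chi\ra\fT$. We set
\[ \widetilde\cN_\chi:=\cN_\chi\times_{\fT}\widetilde\fT \]
and write $\tilde h_\chi:\widetilde\cN_\chi\ra\widetilde\cA$ for the induced projective morphism.

\begin{lemma}\label{lem smooth}
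The morphism $\widetilde\cN_\chi\ra Y$ is smooth.
\end{lemma}
\begin{proof}
Since $\widetilde\fT\ra Y$ is smooth, it suffices to show that $\cN_\chi\ra\fT$ is smooth. Its differential at $G$ is the first map in the exact sequence
\[ \Ext^1_S(G,G)\ra\Ext^1_S(G,G|_E)=\Ext^1_E(G|_E,G|_E)\ra\Ext^2_S(G,G(-E)). \]
As $E$ is anticanonical, the last group is dual to $\Hom(G,G)=\CC$. Thus the image of the differential has codimension at most one. It lies in the hyperplane tangent to $\fT$, so it equals this hyperplane.
\end{proof}

Let $Y^\circ\subset Y$ be the locus where the $p_i$ are distinct and where, for $0<k<n$, no $3k$ of them form a divisor in $|\cO_E(k)|$. This is a dense $S_m$-invariant open subset. Let $\widetilde\cA^\circ\subset\widetilde\cA$ be its preimage and put $\cA^\circ:=\nu(\widetilde\cA^\circ)$. A curve in $\cA^\circ$ is transverse to $E$, and hence reduced. By the second condition it is also irreducible.

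Over $\cA^\circ$, the map $\nu$ is a Galois cover with group $S_m$, and $\widetilde\cN_\chi$ is the base change of $\cN_\chi$. By Lemma \ref{lem smooth}, this part of $\widetilde\cN_\chi$ is dense. Hence $\widetilde\cN_\chi\ra\cN_\chi$ is a projective generically finite morphism of degree $m!$ between smooth varieties of pure dimension $n^2+1$. Pullback and pushforward along it show that
\begin{equation}\label{eq summand}
(h_\chi)_*\one\text{ is a direct factor of }\nu_*(\tilde h_\chi)_*\one .
\end{equation}

\subsection{Specialisation from integral curves}

\begin{prop}\label{prop stalks}
If a morphism $\theta:(h_\chi)_*\one\ra(h_{\chi'})_*\one$ vanishes over $\cA^\circ$, then it vanishes at every geometric point of $\cA_E$.
\end{prop}
\begin{proof}
The argument works over any algebraically closed extension of $\CC$, so it suffices to treat closed points. By \eqref{eq summand}, we may instead consider a morphism
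\[\theta:\nu_*(\tilde h_\chi)_*\one\ra\nu_*(\tilde h_{\chi'})_*\one\]
which vanishes over $\cA^\circ$. By (M2) and the localisation sequence, it is represented by a cycle on $\widetilde\cN_\chi\times_{\cA_E}\widetilde\cN_{\chi'}$ supported over the complement of $\cA^\circ$. As a set, this fibre product is the union over $w\in S_m$ of the fibre products of $\tilde h_\chi$ and $w\tilde h_{\chi'}$ over $\widetilde\cA$. Distributing the components of the cycle among these closed subsets gives
\[ \theta=\sum_{w\in S_m}\nu_*\theta_w,\qquad\theta_w:(\tilde h_\chi)_*\one\ra(w\tilde h_{\chi'})_*\one, \]
where each $\theta_w$ vanishes over $\widetilde\cA^\circ$. By proper base change for $\nu$, it remains to show that $\theta_w$ vanishes on the fibre $\widetilde\cA_y$ over each closed point $y\in Y$.

Choose a smooth pointed curve $(\Gamma,0)\ra(Y,y)$ which sends $\Gamma\setminus\{0\}$ into $Y^\circ$. After shrinking $\Gamma$, choose an \'etale function $t$ on $\Gamma$ which vanishes only at $0$. Pull everything back to $\Gamma$. Let $i$ and $j$ denote the inclusions of $\widetilde\cA_y$ and of its complement into $\widetilde\cA\times_Y\Gamma$.

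By Lemma \ref{lem smooth}, the source and the target of $\theta_w$ are proper pushforwards of $\one$ from schemes that are smooth over $\Gamma$. For such a motive $N$, the specialisation map $i^*N\ra\psi_tj^*N$ is an isomorphism, by smooth and proper base change. This map is natural in $N$. Therefore $i^*\theta_w$ is identified with $\psi_t(j^*\theta_w)=0$.
\end{proof}

\begin{cor}\label{cor nil}
Every morphism $(h_\chi)_*\one\ra(h_{\chi'})_*\one$ over $\cA^\circ$ extends to $\cA_E$, and every extension of an isomorphism is an isomorphism. The kernel of the restriction map
\[\End((h_\chi)_*\one)\ra\End((h_\chi)_*\one|_{\cA^\circ})\]
is a nil ideal.
\end{cor}
\begin{proof}
Morphisms extend by (M2), since we can take closures of cycles.

We claim that an endomorphism $\theta$ of a constructible motive $N$ is nilpotent if it vanishes at all geometric points. By (M1), we have $j^*\theta=0$ for some non-empty open immersion $j$. Let $i$ be the complementary closed immersion. By noetherian induction, $i^*\theta^k=0$ for some $k$. The localisation triangle shows that $\theta^k$ factors through $j_!j^*N\ra N$, and that $\theta$ factors through $N\ra i_*i^*N$. Hence $\theta^{k+1}=0$. Together with Proposition \ref{prop stalks}, this proves the last assertion.

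Finally, let $\alpha$ and $\alpha'$ extend mutually inverse isomorphisms. Then $\alpha\alpha'-\id$ and $\alpha'\alpha-\id$ are nilpotent, so $\alpha$ is invertible.
\end{proof}

\subsection{A correspondence for $\chi$-independence}

\begin{prop}\label{prop generic}
The motives $(h_\chi)_*\one$ and $(h_{\chi'})_*\one$ are isomorphic over $\cA^\circ$.
\end{prop}
\begin{proof}
Over $\widetilde\cA^\circ$, the points $p_i$ are sections of the smooth locus of the universal curve. Tensoring by $\cO((\chi'-\chi)p_i)$ gives isomorphisms of compactified Jacobians $\tau_i:\widetilde\cN_\chi\ra\widetilde\cN_{\chi'}$, which are permuted by $S_m$. The average
\[ \alpha:=\frac1m\sum_{i=1}^m(\tau_i)_*:(\tilde h_\chi)_*\one\ra(\tilde h_{\chi'})_*\one \]
is $S_m$-equivariant, so it descends to $\cA^\circ$. By \cite[Lemma A.6]{AHPL}, it suffices to check that $\alpha$ is invertible at each geometric point.

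Let $C$ be the corresponding integral curve. The connected commutative group $J=\Pic^0(C)$ acts on its compactified Jacobian, and $\tau_1^{-1}\tau_i$ is the action of a point $t_i\in J$. Thus $\Hom(\one,M(J))$, with the Pontryagin product, acts on the motive of the compactified Jacobian. By the main theorem of \cite{AEH}, the Hopf algebra $M(J)$ is the symmetric algebra on a motive $M_1(J)$ with $\Sym^kM_1(J)=0$ for $k\gg0$. Its augmentation ideal is therefore nilpotent. Now $(\tau_1)_*^{-1}\alpha-\id$ is the action of $\frac1m\sum_i([t_i]-[0])$, which lies in this ideal. Hence $\alpha$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm plane}]
The first statement follows from Proposition \ref{prop generic} and Corollary \ref{cor nil}.

For the second, we use the theorem of Maulik, Shen and Yin \cite[Theorem 0.3 and \S4]{MSY1}. It applies to a compactified Jacobian, of any degree and with smooth total space, of a family of integral projective locally planar curves over a smooth base. It states that the relative Chow motive has a decomposition whose realisation is a decomposition into shifted perverse cohomology sheaves. This gives the required decomposition over $\cA^\circ$.

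Complete systems of orthogonal idempotents lift modulo nil ideals. By Corollary \ref{cor nil}, the decomposition therefore extends to $\cA_E$. By \cite[Theorem 0.4]{MS-chi}, the complex $(h_\chi)_*\QQ$ is a sum of shifted intersection complexes with full support. The same is true of the realisation of $\cP_i$, which is a direct factor of it up to shift. As this realisation is perverse over $\cA^\circ$, it is perverse.
\end{proof}

\section{Neighbourhoods of curves in Calabi--Yau threefolds}\label{sec nbhd}

From now on, we fix a cycle $\gamma\in\Chow_\beta(X)$ with reduced support $Z$, and the integers $\chi$ and $\chi'$. In this section, we describe the completion of $\cM_\chi$ along $\rho_\chi^{-1}(\gamma)$ in terms of sheaves on the plane.

\subsection{Projection to the plane}

Choose $k$ coprime to $\chi\chi'$ such that $kH$ is very ample. Then $n:=kH\cdot\beta$ is coprime to $\chi$ and $\chi'$. Let $\pi:X\dashrightarrow S$ be given by three general sections of $\cO_X(kH)$.

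The map $\pi$ is defined near $Z$ and is injective on $Z$ outside a finite set. At a given point of $Z$, the differential of $\pi$ fails to be surjective in codimension two in the space of projections. Since $Z$ is a curve, $\pi$ is smooth on a Zariski neighbourhood $X^\circ$ of $Z$. As $\pi^*\cO_S(1)=\cO_{X^\circ}(kH)$ is ample, $\pi$ is finite on every proper curve in $X^\circ$. We put
\[ Z':=\pi(Z),\qquad a:=\pi_*\gamma\in\cA. \]

A torsor $T$ under $K$ over an open subset of $S$ has a canonical volume form $\Omega_T$. Locally $T\simeq\Tot(K)$, and $\Omega_T$ is the differential of the tautological $2$-form. This is well defined because holomorphic $2$-forms on a surface are closed.

\begin{prop}\label{prop torsor}
There are a holomorphic $K$-torsor $T$ over an analytic neighbourhood of $Z'$, an analytic neighbourhood $N\subset X$ of $Z$, and an open embedding $e:N\hookrightarrow T$ over $S$ with $e^*\Omega_T=\Omega$.
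\end{prop}
\begin{proof}
Let $\cK$ be the sheaf on $Z'$ of germs of holomorphic sections of $K$ on $S$, and let $q:Z\ra Z'$ be the restriction of $\pi$. Let $\mathcal Q$ be the sheaf on $Z$ of germs of holomorphic sections $\alpha$ of $\pi^*K\subset\Omega_X^2$ satisfying $d\alpha=\Omega$. By the Poincar\'e lemma along the fibres of $\pi$, it is a torsor under $q^{-1}\cK$. Hence $q_*\mathcal Q$ is a $\cK$-torsor away from the finite set of points with several preimages.

At such a point $z'$, an element of the stalk of $q_*\mathcal Q$ consists of a germ $\alpha_z$ for each $z\in q^{-1}(z')$. We may add elements of $\cK_{z'}$ to these germs independently. Choose them so that the values $\alpha_z(z)\in K|_{z'}$ are pairwise distinct. These choices extend the $\cK$-torsor across the finite set, to a $\cK$-torsor $\mathcal Q'\subset q_*\mathcal Q$ on all of $Z'$. As $Z'$ is compact, $\mathcal Q'$ is the restriction of a $K$-torsor on a neighbourhood of $Z'$.

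Let $T$ be the torsor of $K$-equivariant maps from this torsor to $K$. The rule $e(x):=(\alpha\mapsto\alpha(x))$ defines a holomorphic map $e$ over $S$, from a neighbourhood of $Z$ to $T$. A local section $\alpha$ of $\mathcal Q'$ identifies $T$ with $\Tot(K)$ and $e$ with $\alpha$. Thus $e^*\Omega_T=d\alpha=\Omega$, and in particular $e$ is a local biholomorphism. By the choice of the germs, it is injective on the compact set $Z$. It is therefore an open embedding on a neighbourhood of $Z$.
\end{proof}

\begin{lemma}\label{lem lifts}
A compact irreducible curve in $T$ maps birationally onto its image in $S$ and is determined by this image. In particular, $\pi_*$ is injective on an analytic neighbourhood of $\gamma$ in $\Chow_\beta(X)$.
\end{lemma}
\begin{proof}
The fibres of $T$ are affine lines, so no compact curve is contracted. Let $C_1$ and $C_2$ be compact irreducible curves with the same image, where we allow $C_1=C_2$. Let $D$ be the normalisation of a one-dimensional component of $C_1\times_SC_2$. The two maps $D\ra T$ differ by a section of the pullback of $K$. This line bundle has negative degree, so the two maps agree, which proves the first statement. The second follows because cycles near $\gamma$ are supported in $N$.
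\end{proof}

Let $\widehat S$ be the completion of $S$ along $Z'$. By GAGA on the infinitesimal neighbourhoods of $Z'$ and $Z$, the torsor $T$ induces an algebraic torsor $\widehat T\ra\widehat S$. Moreover, $e$ identifies the completion of $(X,\Omega)$ along $Z$ with that of $(\widehat T,\Omega_T)$ along $e(Z)$. The fibrewise affine functions on $\widehat T$ form an extension
\begin{equation}\label{eq ext}
0\ra\cO_{\widehat S}\ra\cE\ra K^{-1}\ra0,
\end{equation}
whose class we denote by $c\in H^1(\widehat S,K)$.

\subsection{Sheaves on the torsor}

Let $\widehat\cM_\chi$ and $\widehat\cN_\chi$ be the completions of $\cM_\chi$ and $\cN_\chi$ along their fibres over $\gamma$ and $a$. Let $\cL$ be the complex on $\cN_\chi$ with fibres $\RHom_S(G,G\otimes K)$. For stable $G$ we have $\Hom(G,G\otimes K)=0$. By Serre duality, the only cohomology sheaves of $\cL$ are
\[ \mathcal H^1(\cL)=\Omega^1_{\cN_\chi},\qquad\mathcal H^2(\cL)=\cO_{\cN_\chi}. \]
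They are locally free and so commute with base change. Tensoring \eqref{eq ext} with $\cG$ therefore defines a $1$-form
\[ \sigma:=c\otimes\id_{\cG}\in H^0(\widehat\cN_\chi,\Omega^1). \]

\begin{prop}\label{prop formal}
Pushforward along $\pi$ identifies $\widehat\cM_\chi$ with the zero locus of $\sigma$ in $\widehat\cN_\chi$.
\end{prop}
\begin{proof}
Let $G$ be a sheaf on $S$ supported on $Z'$, or a flat family of such sheaves. A lift of $G$ to $\widehat T$ is a map $\cE\otimes G\ra G$ which is the identity on $\cO\otimes G$. There is no commutativity condition, as the fibres of $\widehat T$ are one-dimensional. Equivalently, a lift is a splitting of the tensor product of \eqref{eq ext} with $G$.

If $G$ is pure with Fitting support $a$, then by Lemma \ref{lem lifts} every lift is supported on $e(Z)$ and has cycle $e(\gamma)$. So pure sheaves on $X$ with cycle $\gamma$ correspond to pure sheaves on $S$ with Fitting support $a$ together with a splitting. The same holds for flat families all of whose closed fibres are of this kind.

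We claim that $F$ is stable if and only if $G=\pi_*F$ is stable. If $G$ is stable, then so is $F$, since $\pi_*$ is exact and divides all slopes by $k$. Conversely, let $F$ be stable and let $G_1\subset G$ be the first step of the Harder--Narasimhan filtration. The action of $\cE$ induces a map
\[ K^{-1}\otimes G_1=G_1(3)\ra G/G_1. \]
The source is semistable, and its slope exceeds all Harder--Narasimhan slopes of the target. So this map vanishes, and $G_1$ comes from a subsheaf of $F$. Since $F$ is stable, $G_1=G$. Thus $G$ is semistable, and it is stable by coprimality.

Finally, consider a family of stable sheaves $G$ over an affine scheme. A splitting exists if and only if the pullback of $\sigma$ vanishes. It is then unique, because $\cL$ has no cohomology in degree zero after any base change.
\end{proof}

\subsection{The potential}

Let $Q_0$ be an equation of the curve $a$. Write the universal equation near $a$ as $Q=Q_0+\sum a_iQ_i$, where the $a_i$ are affine coordinates on $\cA$. The coefficients of the power series $\log(Q/Q_0)$ in the $a_i$ are rational functions with poles along $Z'$. They define classes in
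\[H^1_{Z'}(S,\cO_S)=H^0(S,\cO_S(*Z')/\cO_S).\]
Using the trace $\int:H^2_{Z'}(S,K)\ra\CC$, we set
\begin{equation}\label{eq potential}
\hat f:=\int c\cup\log(Q/Q_0)\in\widehat\cO_{\cA,a}.
\end{equation}
This series vanishes at $a$ and does not involve $\chi$.

\begin{lemma}\label{lem potential}
Up to a universal sign, which we absorb into $\hat f$, we have $\sigma=d(\hat f\circ h_\chi)$.
\end{lemma}
\begin{proof}
Let $v$ be a local vector field on $\widehat\cN_\chi$, viewed as a class in $\Ext^1(\cG,\cG)$. Since $\cG$ is supported on $Z'$, the trace of $v$ is a class in $H^1_{Z'}(S,\cO_S)$ with coefficients in $\cO_{\widehat\cN_\chi}$. The Serre pairing is
\[ \langle\sigma,v\rangle=\int\tr\big((c\otimes\id)\circ v\big)=\int c\cup\tr(v). \]
The class $\tr(v)$ is a section of $\cO_S(*Z')/\cO_S$, so it can be computed locally on $S$. There $\cG$ is the cokernel of a square matrix $\Phi$, and $v$ is represented by the matrix $v(\Phi)$. Off $Z'$ this class has the null-homotopy $\Phi^{-1}v(\Phi)$. Hence, up to sign,
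\[ \tr(v)=\tr(\Phi^{-1}v(\Phi))=v(\det\Phi)/\det\Phi\quad\text{modulo regular functions.} \]
As $\det\Phi$ is a unit multiple of $Q$, this is the class of $v(\log(Q/Q_0))$.
\end{proof}

\section{Critical charts over the Chow variety}\label{sec charts}

We now know that $\widehat\cM_\chi=\Crit(\hat f\circ h_\chi)$ as formal schemes. In this section, we show that this description is compatible with the d-critical structure, and then we make it algebraic.

\subsection{Comparison of d-critical structures}

\begin{prop}\label{prop dcrit}
There is a universal constant $\kappa\neq0$ with the following property. Let $x\in\rho_\chi^{-1}(\gamma)$ be a closed point, let $P=\widehat\cO_{\cN_\chi,x}$, and let $I\subset P$ be the ideal of $\widehat\cM_\chi$. Then $s_\chi=\kappa\,\hat f\circ h_\chi$ in $P/I^2$.
\end{prop}
\begin{proof}
Choose coordinates $u_1,\dots,u_r$ on $P$ and write $\sigma=\sum\sigma_i\,du_i$. We will deform $\widehat T$ to $\Tot(K)$ and use homogeneity.

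Let $\cE_\lambda$ be the extension on $\widehat S\times\Spec\CC[\lambda]$ with class $\lambda c$. Let $p:\widehat T_\lambda\ra\widehat S\times\Spec\CC[\lambda]$ be the associated torsor. Its local fibre coordinates are related by $y_i=y_j+\lambda c_{ij}$. Thus $\GG_m$ acts on $\widehat T_\lambda$, with $\lambda$ and the $y_i$ of weight one. The volume form relative to $\CC[\lambda]$ then has weight one.

Consider the graded Koszul algebra
\[ R:=P[\lambda,\xi_1,\dots,\xi_r], \]
where $\xi_i$ has degree $-1$, weight one and differential $\lambda\sigma_i$. Over $P$ we have $\cL[1]\simeq\Omega^1_P\oplus P[-1]$. Over $R$, the element $\sum\xi_i\,du_i$ is a null-homotopy of the extension class $\lambda\sigma$ in this complex. It therefore defines a section $K^{-1}\otimes\cG\ra\cE_\lambda\otimes\cG$ over $R$. We compose this with the evaluation map $p^*\cE_\lambda\ra\cO$ and put
\[ \cF:=\mathrm{Cone}\big(p^*(K^{-1}\otimes\cG)\ra p^*\cG\big). \]
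This is a $\GG_m$-equivariant family of perfect complexes on $\widehat T_\lambda$, parametrised by $R$. Over $H^0(R)$, it is the usual two-term resolution of the unique lift of $\cG$. In particular, its support is finite over $Z'\times\Spec\CC[\lambda]$. By (D1), we obtain
\[ \omega(\cF)\in H^1(\mathrm{Fil}^2\DR(R/\CC[\lambda])). \]
The Chern character is invariant and the volume form has weight one. Hence $\omega(\cF)$ has weight one.

The weight one part of this de Rham complex is
\[ \lambda\,\Omega_P^\bullet\ \oplus\ \bigoplus_i\xi_i\,\Omega_P^\bullet\ \oplus\ \bigoplus_id\xi_i\,\Omega_P^\bullet. \]
It has no terms of internal degree less than $-1$. So a closed $2$-form of degree $-1$ and weight one has no higher components. It has the form $\sum(d\xi_i\,\alpha_i+\xi_i\,\eta_i)$ with $\alpha_i\in\Omega^1_P$ and $\eta_i\in\Omega^2_P$, and it is killed by the de Rham differential $d$. The last condition determines $\eta_i$ from $\alpha_i$, and we get
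\begin{equation}\label{eq exact}
\omega(\cF)=d\Big(\sum_i\xi_i\alpha_i\Big).
\end{equation}

The $\alpha_i$ can be read off from the underlying $2$-form along $\lambda=\xi=0$. There the threefold is $\Tot(K)$ and $\cF=z_*\cG$, where $z$ is the zero section. We have
\[ \RHom(z_*\cG,z_*\cG)=\RHom_S(\cG,\cG)\oplus\RHom_S(\cG,\cG\otimes K)[-1], \]
and Serre duality on $\Tot(K)$ pairs the two summands by Serre duality on $S$. The Kodaira--Spencer class of $\partial/\partial u_j$ is the corresponding element of $\Ext^1_S(\cG,\cG)$. For $\lambda=0$, the section used to define $\cF$ is the Higgs field $\sum\xi_i\,du_i$. So the Kodaira--Spencer class of $\partial/\partial\xi_i$ is, up to sign, $du_i\in\Ext^1_S(\cG,\cG\otimes K)$. By (D2), we conclude that $\alpha_i=\kappa\,du_i$ for a universal constant $\kappa\neq0$.

Equation \eqref{eq exact} now gives $\omega(\cF)=\kappa\sum d\xi_i\,du_i$ over all of $R$. Set $\lambda=1$. By Lemma \ref{lem potential}, $R$ becomes the Koszul algebra on the partial derivatives of $\hat f\circ h_\chi$. By Proposition \ref{prop formal}, $\cF$ becomes an extension of the universal sheaf on $X$ over $P/I$. By (D1), its form is the same whether computed on $\widehat T$ or on $X$. The proposition follows from \eqref{eq darboux}.
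\end{proof}

From now on we replace $\hat f$ by $\kappa\hat f$.

\subsection{Algebraisation}

For a morphism $B\ra\cA$, we write $\cN_{\chi,B}:=\cN_\chi\times_{\cA}B$, and we denote its projection to $B$ again by $h_\chi$.

\begin{thm}\label{thm charts}
There are a Zariski open neighbourhood $W$ of $\gamma$, a factorisation of $\pi_*:W\ra\cA$ into a finite injective morphism $\iota:W\ra B$ and an \'etale morphism $B\ra\cA$, and a regular function $f$ on $B$, with the following property. For both $\epsilon=\chi$ and $\epsilon=\chi'$, pushforward along $\pi$ makes $(\cN_{\epsilon,B},f\circ h_\epsilon)$ a global critical chart for $(\rho_\epsilon^{-1}(W),s_\epsilon)$.
\end{thm}
\begin{proof}
Start with the open set $W$ of cycles supported in $X^\circ$, and write $M_\epsilon:=\rho_\epsilon^{-1}(W)$. Stability is an open condition and $\rho_\epsilon$ is proper. By Proposition \ref{prop formal}, we can therefore shrink $W$ so that $\pi_*$ defines morphisms $M_\epsilon\ra\cN_\epsilon$.

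By Lemmas \ref{lem lifts} and \ref{lem factor}, after shrinking $W$ again, there is a factorisation $W\ra B\ra\cA$ as in the statement, with $B$ affine. Put $b:=\iota(\gamma)$. In what follows we freely shrink $B$ around $b$, and we shrink $W$ accordingly.

By topological invariance of the \'etale site, $M_\epsilon\ra\cA$ lifts to $B$. We obtain a proper morphism $M_\epsilon\ra\cN_{\epsilon,B}$. By Proposition \ref{prop formal}, it is a closed immersion over $b$, and hence over a neighbourhood of $b$. Let $\cI_\epsilon$ be its ideal. The completion of $\cI_\epsilon$ along the fibre over $b$ is the ideal of coefficients of $d(\hat f\circ h_\epsilon)$.

Since $h_\epsilon$ is proper, the $\cO(B)$-module
\[ L:=\bigoplus_{\epsilon}H^0(\cN_{\epsilon,B},\cO/\cI_\epsilon^2) \]
is finitely generated. It contains the element $s:=(s_\chi,s_{\chi'})$. Let $\fm\subset\cO_{B,b}$ be the maximal ideal, and let $\fa$ be the kernel of the pullback map $\cO_{B,b}\ra L_b$. By the theorem on formal functions and Proposition \ref{prop dcrit}, the element $\hat f\in\widehat\cO_{B,b}=\widehat\cO_{\cA,a}$ maps to $s$ in $\widehat L_b$.

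Completion is faithfully flat, so $s$ is the image of some $f\in\cO_{B,b}$. Then $\hat f-f$ lies in the completion $\hat\fa$. After changing $f$ by an element of $\fa$, we may assume that
\begin{equation}\label{eq approx}
\hat f-f\in\fm^2\hat\fa .
\end{equation}
Shrink $B$ so that $f$ is regular on $B$ and $s_\epsilon=f\circ h_\epsilon\bmod\cI_\epsilon^2$. In particular, the coefficients of $d(f\circ h_\epsilon)$ lie in $\cI_\epsilon$.

It remains to show that these coefficients generate $\cI_\epsilon$ at each closed point $x$ over $b$; by properness, they then do so over a neighbourhood of $b$. The pullback of $\fa$ is contained in $\cI_\epsilon^2$. By \eqref{eq approx} and the Leibniz rule,
\[ d(\hat f\circ h_\epsilon)-d(f\circ h_\epsilon)\in\fm_x\,\cI_\epsilon\,\Omega^1 \]
over the completed local ring at $x$. The coefficients of $d(\hat f\circ h_\epsilon)$ generate $\cI_\epsilon$ there. By Nakayama's lemma, so do those of $d(f\circ h_\epsilon)$. This includes the points outside $M_\epsilon$, where $\cI_\epsilon$ is the unit ideal.
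\end{proof}

\section{Motivic $\chi$-independence}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main GV}]
Take $W$, $B$ and $f$ as in Theorem \ref{thm charts}. Choose a smooth cubic $E$ which is not a component of the curve $a$, and shrink $B$ so that it maps to $\cA_E$. Both charts have dimension $n^2+1$. Their orientations are Calabi--Yau, since the canonical bundle of $\cN_{\epsilon,B}$ is pulled back from $B$ (see \S\ref{sec sheaves}).

Proper base change for vanishing cycles gives
\begin{equation}\label{eq main}
\iota_*(\rho_\epsilon)_*\DT_\epsilon\simeq(h_\epsilon)_*\phi_{f\circ h_\epsilon}(\one)[n^2]\simeq\phi_f\big((h_\epsilon)_*\one\big)[n^2]
\end{equation}
in $\DM(B)$, compatibly with the monodromy. The motive $(h_\epsilon)_*\one$ on $B$ is pulled back from $\cA_E$, and the function $f$ is the same for $\chi$ and $\chi'$. We can therefore apply $\phi_f$ to the isomorphism of Theorem \ref{thm plane}. This gives an isomorphism between the motives \eqref{eq main} for $\chi$ and $\chi'$. It commutes with the monodromy, which is natural in the argument of $\phi_f$.

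The morphism $\iota$ is a universal homeomorphism onto a closed subscheme. By (M1), the functor $\iota_*$ is fully faithful, with left inverse $\iota^*$. This proves Theorem \ref{main}.

For Theorem \ref{main GV}, put
\[ \GV_i:=\iota^*\phi_f(\cP_i|_B)[-1]. \]
The decomposition follows from \eqref{eq main} and Theorem \ref{thm plane}. The Betti realisation of $\phi_f(\cP_i|_B)[-1]$ is perverse, because $\phi_f[-1]$ preserves perverse sheaves. Up to shift this motive is a direct factor of \eqref{eq main}, so it is supported on $\iota(W)$. Hence the realisation of $\GV_i$ is perverse.
\end{proof}

\begin{rmk}
The space $\cM_1$ does not depend on $H$: a pure sheaf with $\chi=1$ is stable exactly when all its proper subsheaves have $\chi\leq0$. Taking $\chi'=1$ therefore compares every coprime pair $(H,\chi)$ with one fixed moduli space.
\end{rmk}

\subsection{Consequences}

For a cycle $\delta\in W$, Maulik and Toda \cite{MT} define local Gopakumar--Vafa invariants by the following formula with $\chi=1$:
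\[ \sum_{g\geq0}n_{g,\delta}(\chi)\,(y^{1/2}+y^{-1/2})^{2g}=\sum_i\chi_{\mathrm{top}}\big({}^p\mathcal H^i((\rho_\chi)_*\varphi_\chi)_\delta\big)\,y^i . \]
Here $\varphi_\chi$ is taken for a Calabi--Yau orientation near $\delta$, whose choice does not affect these numbers. The global invariant $n_{g,\beta}(\chi)$ is the integral of $n_{g,\delta}(\chi)$ over $\Chow_\beta(X)$ with respect to the Euler characteristic.

\begin{cor}\label{cor results}
In the situation of Theorem \ref{main}, the following are the same for $\chi$ and $\chi'$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item For each locally closed subset $V\subset W$, and in particular for each single cycle, the compactly supported motive of $\rho_\chi^{-1}(V)$ with coefficients in $\DT_\chi$, as an object of $\DM(\CC,\QQ)$ with monodromy.
\item The critical motivic cohomology groups, or critical higher Chow groups,
\[ \Hom_{\DM(\rho_\chi^{-1}(W))}\big(\one,\DT_\chi(q)[p]\big)\simeq\bigoplus_i\Hom_{\DM(W)}\big(\one,\GV_i(q)[p-i]\big). \]
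\item The local invariants $n_{g,\delta}(\chi)$ and the global invariants $n_{g,\beta}(\chi)$, for all $g$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), restrict the isomorphism of Theorem \ref{main} to $V$, use proper base change, and push forward with compact support. Part (ii) follows from Theorems \ref{main} and \ref{main GV} by adjunction. For (iii), the sheaf ${}^p\mathcal H^i((\rho_\chi)_*\varphi_\chi)$ is the Betti realisation of $\GV_i$ for both $\chi$ and $\chi'$. This gives the equality of the local invariants. The global statement follows, since the sets $W$ cover the Chow variety.
\end{proof}

\appendix

\section{Locally injective morphisms}

The following lemma allowed us to work Zariski locally, rather than \'etale locally, on the Chow variety.

\begin{lemma}\label{lem factor}
Let $q:W\ra A$ be a morphism of reduced schemes which is injective on an analytic neighbourhood of a closed point $\gamma$. After replacing $W$ by a Zariski open neighbourhood of $\gamma$, the morphism $q$ factors as a finite injective morphism $W\ra B$ followed by an \'etale morphism $B\ra A$, with $B$ affine.
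\end{lemma}
\begin{proof}
The morphism $q$ is quasi-finite at $\gamma$. By Zariski's main theorem, there are an \'etale neighbourhood $(B_1,b_1)$ of $q(\gamma)$ and an open subset $W_1\subset W\times_AB_1$ which is finite over $B_1$ and whose only point over $b_1$ is $(\gamma,b_1)$.

The set of points of $B_1$ with more than one preimage in $W_1$ is constructible, and it avoids an analytic neighbourhood of $b_1$. After shrinking $B_1$, we may thus assume that $W_1\ra B_1$ is injective. It is then a finite universal homeomorphism onto its reduced image $C_1$. Replace $W$ by the image of $W_1$, and put $W_2:=W_1\times_WW_1$. We will descend $C_1$ along the \'etale cover $W_1\ra W$.

By topological invariance of the \'etale site, the first projection $W_2\ra W_1$ is the base change of an \'etale morphism $p_1:C_2\ra C_1$. The map $W_2\ra C_2$ is a universal homeomorphism over $A$. Since $B_1$ is \'etale over $A$, the composite of the second projection with $W_1\ra B_1$ descends uniquely to $C_2$. As $C_2$ is reduced, this gives a morphism $p_2:C_2\ra C_1$.

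The morphism $p_2$ is unramified, because $C_2$ is unramified over $A$. It is universally open, because up to universal homeomorphisms it is the second projection. An unramified morphism is \'etale locally a closed immersion, and $C_1$ is reduced, so $p_2$ is \'etale. The map $(p_1,p_2)$ is unramified and injective, and hence a monomorphism. The unit, inverse and composition of the groupoid $W_2\rightrightarrows W_1$ descend in the same way. Thus $C_2\rightrightarrows C_1$ is an \'etale equivalence relation.

Its quotient $C$ is an algebraic space which is unramified over $A$. The induced map $W\ra C$ becomes $W_1\ra C_1$ after \'etale base change, so it is a finite universal homeomorphism. In particular, $C$ is separated. Being separated and quasi-finite over a scheme, it is a scheme \cite[II.6.16]{Knutson}. Finally, by \cite[18.4.7]{EGA}, the unramified morphism $C\ra A$ is, Zariski locally on $C$, a closed immersion into an affine scheme $B$ \'etale over $A$.
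\end{proof}

\end{document}
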